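\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\sO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\adj}{adj}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Wr}{\mathrm{Wr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
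\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\begin{document}
\title[Pink's conjecture in powers of abelian surfaces]{A degree bound for Pink's conjecture for curves inside powers of a family of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Pink's conjecture for a curve in a fibre power of a family of abelian surfaces with generic endomorphism ring $\Z$. We allow all algebraic subgroups of the fibres, including those which do not spread out over the base. We prove that the curve meets the subgroups of codimension at least three in a finite set. For curves without a certain symmetry, we prove the conjecture itself, which is the same statement in codimension two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $S$ be a smooth irreducible curve over $\Qb$. Let $A\to S$ be a non-isotrivial abelian scheme of relative dimension two whose geometric generic fibre has endomorphism ring $\Z$. Let $P=(P_1,\ldots,P_n)$ be a section of $A^n$, and suppose that the $P_i$ are linearly independent over $\Z$. Define
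\[
Z^{[r]}:=\{s\in S(\Qb):P(s)\text{ lies in an algebraic subgroup of }A_s^n\text{ of codimension}\geq r\}.
\]
Pink's conjecture \cite[Conjecture 6.1]{pink} predicts that $Z^{[2]}$ is finite. The conjecture for any curve in $A^n$ which is defined over $\Qb$ and dominates $S$ reduces to this statement, by base change to the normalisation of the curve.

For $n=1$ the prediction is a theorem of Masser and Zannier \cite{MZ}. For curves in a fixed abelian variety the conjecture was proved by Habegger and Pila \cite{HP}. Barroero and Capuano \cite{BC} proved finiteness for curves in any abelian scheme over a curve, provided one only intersects with \emph{flat} subgroup schemes; see \cite{BCGT} for higher dimensions. The remaining subgroups live in fibres with extra endomorphisms. These have been treated for CM fibres by Barroero \cite{barroero} and Ferrigno \cite{ferrignoCM}, for fibres in a fixed isogeny class by Dill \cite{dill}, and for asymmetric curves in products of elliptic families by Ferrigno \cite{ferrignoIso}. In each case the condition on the fibre gives control of its height.

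In our setting the difficulty comes from the fibres lying on Humbert surfaces. There are infinitely many of these, and the known height bounds, including Silverman's specialisation theorem, do not apply to their extra subgroups. To our knowledge there was no finiteness result for these subgroups.

Let $\Lambda:=\bigoplus\Q P_i$. A \emph{symmetry} of $P$ consists of an irreducible curve $Y$ with non-constant maps $x,x':Y\to S$, a quasi-isogeny $\rho:x^*A\to x'^*A$, a plane $\Pi\subset\Lambda$, and an element $\iota\in\GL(\Pi)$ \emph{of trace zero}, such that
\[
\rho(x^*(\iota R))=x'^*R\qquad\text{for all }R\in\Pi.
\]
We say that $P$ has property (*) if it has no symmetry. For instance, suppose that $x^*A$ and $x'^*A$ are isogenous only when $x=x'$. Then $\rho$ and $\iota$ must be scalars, so every $P$ has property (*). An explicit family is given in Example \ref{ex}.

\begin{theorem}\label{thm:main}
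Let $A$ and $P$ be as above.
\begin{enumerate}
\item The set $Z^{[3]}$ is finite.
\item If $P$ has property (*), then $Z^{[2]}$ is finite. That is, Pink's conjecture holds for the curve $P(S)\subset A^n$.
\end{enumerate}
\end{theorem}

We do not prove Pink's conjecture when (*) fails. This happens, for example, if an involution of $S$ preserves $A$, fixes $P_1$ and negates $P_2$. In such cases we only obtain part (1).

On a simple fibre, a single linear relation cuts out a subgroup of codimension two. Hence we have the following specialisation result.

\begin{corollary}
Suppose $P$ has property (*). For all but finitely many $s\in S(\Qb)$ such that $A_s$ is simple, the points $P_1(s),\ldots,P_n(s)$ are linearly independent over $\End(A_s)$.
\end{corollary}

Let $Z_H^{[r]}\subset Z^{[r]}$ be the subset on which $\End^0(A_s):=\End(A_s)\otimes\Q$ has dimension two, and so is either a real quadratic field or $\Q\times\Q$. Let $K$ be a number field over which $S$, $A$ and $P$ are defined. The body of the paper is the proof of the following.

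\begin{theorem}\label{thm:deg}
The degree $[K(s):K]$ is bounded on $Z_H^{[3]}$. If $P$ has property (*), it is bounded on $Z_H^{[2]}$.
\end{theorem}

Theorem \ref{thm:main} is obtained by combining this with three known results, which we state in the form needed here.

\begin{theorem}\label{thm:known}
The following subsets of $S(\Qb)$ are finite.
\begin{enumerate}
\item \textup{(Barroero--Capuano \cite[Theorem 1.1]{BC})} The set of $s$ such that the $P_i(s)$ are linearly dependent over $\Z$.
\item \textup{(Cadoret--Tamagawa \cite[Theorem 1.1]{CT})} For a given prime $\ell$ and integer $d$, the set of $s$ with $[K(s):K]\leq d$ such that the Galois image on $T_\ell A_s$ is not open in the image of $\pi_1(S)$.
\item \textup{(Zilber--Pink for curves in $\mathcal A_2$, \cite{OAI})} The set of $s$ with $\dim\End^0(A_s)>2$.
\end{enumerate}
\end{theorem}

Part (2) applies because the geometric monodromy of $A$ has the perfect Lie algebra $\mathfrak{sp}_4$. Part (3) applies because $S$ is Hodge generic, and the points in question lie on special subvarieties of dimension at most one.

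\begin{proof}[Proof of Theorem \ref{thm:main}]
Fibres with $\End(A_s)=\Z$ are covered by part (1) of Theorem \ref{thm:known}, and those with $\dim\End^0(A_s)>2$ by part (3). The other points have bounded degree by Theorem \ref{thm:deg}. Their Galois image is not open, so part (2) applies.
\end{proof}

This is our only use of the preprint \cite{OAI}. Theorem \ref{thm:deg}, and the finiteness of $Z_H^{[3]}$ and (under (*)) of $Z_H^{[2]}$, do not depend on it.

\subsection{The $p$-adic approach to exceptional subgroups}
We fix a large prime $p$ and show that $Z_H^{[2]}$ lies in finitely many closed $p$-adic discs. We then bound the number of conjugates of a point on each disc. Bounding degrees by confining conjugates to closed discs is a technique used by Dogra and Pandit \cite{DP} for curves in a fixed abelian variety. It builds on the work of Buium \cite{buium:96} on unramified torsion points and of Coleman \cite{coleman} on ramified ones; see also Dogra and Saha \cite{DS}. Two problems arise for exceptional subgroups in a family.

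The first is ramification, as the equations are no longer linear in abelian integrals. We compare two counts for the zeroes of the local equation of a Humbert surface. The Frobenius structure bounds their total number from above, while Serre--Tate theory shows that near the boundary of a residue disc they come in clusters of size at least $p$. So a highly ramified point has many conjugates close together, and the Ax--Schanuel theorem shows that this happens only finitely often.

The second is that the conjugates of $s$ lie on different local branches of the Humbert surface. A relation has the form $R_1(s)=\beta R_2(s)$ with $R_i\in\Lambda$ and $\beta^2=D\in\Q$. The conjugates share $R_1$, $R_2$ and $D$, but not $\beta$. We eliminate $\beta$ using its self-adjointness for a pairing $h$ between the Lie algebras at $s$ and at its Frobenius conjugate. This is a $p$-adic analogue of the hermitian form of the polarisation, of the kind underlying Buium's differential modular forms \cite{buium:00}. The result is a pair of analytic equations in two variables which depend only on $(R_1,R_2,D)$. Property (*) ensures that the relevant solutions are isolated. Points are also paired with their Frobenius conjugates, for a different purpose, in the $G$-function arguments of \cite{papas} and the references there.

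\subsection{Plan of the paper}
Section \ref{sec:periods} contains the results we need over $\C$. In section \ref{sec:crystal} we choose $p$ and recall the crystalline structure. In section \ref{sec:close} we show that points of $Z_H^{[2]}$ rarely have many close conjugates. In section \ref{sec:ram} we bound ramification and confine $Z_H^{[2]}$ to finitely many closed discs. Theorem \ref{thm:deg} is proved in section \ref{sec:deg}.

\subsection{Notation}
The theorems and property (*) are unaffected by passing to a finite cover of $S$, adding or removing finitely many points, applying an isogeny, or enlarging $K$. So we assume that $A$ is principally polarised with a level structure, and is semistable over the smooth compactification $\overline S$. We assume that the points of $\overline S-S$, called \emph{cusps}, are $K$-rational points of bad reduction, at which the $P_i$ meet the identity component.

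We write $Z:=Z_H^{[2]}$, and $P_a:=\sum a_iP_i$ for $a\in\Q^n$. Relations between points are taken modulo torsion. For $s\in Z$ we choose a nonzero $\beta\in\End^0(A_s)$ of trace zero. It is fixed by the Rosati involution, and $\beta^2=D\in\Q_{>0}$. Put
\[
\cR_s:=\{(a,b)\in\Q^n\times\Q^n:P_a(s)=\beta P_b(s)\}.
\]
This space is stable under $(a,b)\mapsto(Db,a)$. It is isomorphic to $\Hom(B,A_s)\otimes\Q$, where $B$ is the largest quotient of $A_s^n$ in which $P(s)$ is torsion. Hence $\dim\cR_s=\dim B$, and $s\in Z_H^{[r]}$ if and only if $\dim\cR_s\geq r$. For $\sigma\in\Gal(\Qb|K)$, the pair $(\sigma s,\sigma\beta)$ has the same $D$ and the same space of relations.

\section{Periods and functional transcendence}\label{sec:periods}
\subsection{Period coordinates}
Let $M=[\Z^n\to G]$ be a 1-motive over a smooth base, with $G$ semiabelian of relative dimension two. Its covariant de Rham realisation is a bundle with connection $\cM$, which sits in a horizontal exact sequence
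\[
0\to H\to\cM\to\sO^n\to0,
\]
where $H$ is the realisation of $G$. We write $\Fil$ for the kernel of $\cM\to\Lie G$. Unless otherwise stated, $M$ is the 1-motive $[\Z^n\to A]$ defined by $P$. In that case $H$ carries a symplectic form $\langle\ ,\ \rangle$, and $L:=\Fil\cap H$ is Lagrangian.

By an \emph{arc} on $S$ we mean a non-constant point $x\in S(\C[\![u]\!])$. We replace $u$ by a root of $u$ whenever convenient. Along $x$, choose a horizontal symplectic basis of $H$ whose first two vectors map to a basis of $\Lie A$, and horizontal lifts of the basis of $\sO^n$. Then $\cM\to\Lie A$ has matrix
\[
(1,\tau,z_1,\ldots,z_n),
\]
where $\tau$ is a symmetric $2\times2$ matrix and the $z_i$ are column vectors. The fields $\C(\tau)$ and $\C(\tau,z)$ do not depend on the choices. We put $z_a:=\sum a_iz_i$. In the same way, any point $R$ of $A_x$ which is algebraic over $\C(x)$ has a vector $z_R$, well defined up to $\C^2+\tau\C^2$. Two arcs are \emph{isogenous} if the corresponding abelian surfaces are isogenous over $\overline{\C(\!(u)\!)}$.

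We use the following case of Gao's mixed Ax--Schanuel theorem.

\begin{theorem}[Gao, \cite{gao}]\label{thm:AS}
Let $x_1,\ldots,x_c$ be pairwise non-isogenous arcs. For each $j$, let $R_{j1},\ldots,R_{jr}$ be $\Z$-linearly independent points of $A_{x_j}$ which are algebraic over $\C(x_j)$. Then the field generated by all the $x_j$, $\tau_j$ and $z_{R_{ji}}$ has transcendence degree at least $1+c(3+2r)$ over $\C$.
\end{theorem}
\begin{proof}
Let $\mathfrak A$ be the universal abelian surface. If we use bases of singular homology, the data form a formal curve on the graph of the uniformisation of $(\mathfrak A^r)^c$, where $\mathfrak A^r$ is the fibre power. The Zariski closure of this formal curve meets the graph in an analytic set. Let $\mathcal Z$ be an irreducible component containing the curve. By \cite[Theorem 1.1]{gao}, the transcendence degree is at least $\dim\mathcal Z$ plus the dimension of the smallest weakly special subvariety containing the image of $\mathcal Z$.

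We claim that this subvariety is all of $(\mathfrak A^r)^c$. The connected algebraic monodromy group of its base surjects onto each factor of $\Sp_4^c$. If it were a proper subgroup, then by Goursat's lemma two of the local systems would become isomorphic on a finite cover. The isomorphism would be unique up to a scalar, hence a morphism of Hodge structures by the theorem of the fixed part, and two of the arcs would be isogenous. So the base is everything. As there is no constant part, the subvariety is a torsion translate of an abelian subscheme. The independence of the $R_{ji}$ proves the claim.
\end{proof}

In particular, along a single arc the $3+2r$ entries of $\tau$ and of the $z_{R_i}$ are algebraically independent.

\subsection{The Humbert equation}
Let $V\subset\End(H)$ be the rank five bundle of self-adjoint endomorphisms of trace zero. Given a local basis $\omega_1,\omega_2$ of $L$, define a section $\varpi$ of $V^\vee$ by $\varpi(\beta)=\langle\beta\omega_1,\omega_2\rangle$. The form $\langle\beta\,\cdot,\cdot\rangle$ is alternating, so $\beta$ preserves $L$ if and only if $\varpi(\beta)=0$. In that case its actions on $L$ and on $\Lie A=L^\vee$ are dual, so both have trace zero.

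If $\beta$ is horizontal, a direct calculation in period coordinates gives
\begin{equation}\label{eq:humbert}
\varpi(\beta)=\Omega\cdot(c_0+c_1\tau_{11}+c_2\tau_{12}+c_3\tau_{22}+c_4\det\tau).
\end{equation}
Here $\Omega$ is a unit, and the $c_i$ are the coordinates of $\beta$ in a horizontal basis of $V$. This holds over any ring in which $2$ is invertible. Let $\nabla$ be the covariant derivative for a local coordinate on $S$. As the entries of $\tau$ are algebraically independent, the Wronskian
\[
\Wr:=\det(\varpi,\nabla\varpi,\ldots,\nabla^4\varpi)
\]
is not identically zero.

\subsection{Isogenous arcs}
\begin{lemma}\label{lemma:hecke}
There are positive integers $\kappa$ and $d_0$ with the following properties. Any arc is isogenous to at most $\kappa$ arcs, and between two isogenous arcs there is an isogeny of degree dividing $d_0$.
\end{lemma}
\begin{proof}
The locus in $S\times S$ of pairs admitting an isogeny of given degree is quasi-finite over both factors. So two isogenous arcs lie on an irreducible curve $Y\subset S\times S$, dominating both factors, on which the two pullbacks of $A$ are generically isogenous. It suffices to show that there are finitely many such $Y$.

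Let $C$ be the closure of the image of $S$ in $\mathcal A_2$, and let $\widetilde C$ be an irreducible component of its preimage in Siegel space. Let $\Gamma$ and $\Gamma'$ be the stabilisers of $\widetilde C$ in $\PSp_4(\Z)$ and $\PSp_4(\mathbb R)$. The Lie algebra of the closed subgroup $\Gamma'$ is proper, and is normalised by the Zariski dense group $\Gamma$. So it is zero, and $\Gamma'$ is discrete. Thus $\Gamma'$ acts properly discontinuously on $\widetilde C$, preserving the invariant area. Since $\Gamma\backslash\widetilde C$ has finite area, $\Gamma$ has finite index in $\Gamma'$.

An isogeny over $Y$ respects the polarisations up to a scalar. So a germ of $Y$ lifts to the graph of some $g\in\PSp_4(\mathbb R)$ carrying a germ of $\widetilde C$ into $\widetilde C$. Then $g\in\Gamma'$, and the closure of the image of $Y$ in $C\times C$ depends only on the coset $\Gamma g$.
\end{proof}

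\begin{example}\label{ex}
Let $f$ be a quintic with distinct roots $\alpha_i$ and four distinct critical values. Let $A$ be the Jacobian of $y^2=f(x)+t^2$, which has generic endomorphism ring $\Z$ by \cite{zarhin}. It descends to the line with coordinate $w=t^2$. There it has potentially good reduction away from four nodal fibres. Suppose that the normalisations of these fibres are pairwise non-isogenous elliptic curves.

By Lemma \ref{lemma:hecke} and L\"uroth's theorem, the isogeny classes of arcs on the $w$-line are the fibres of a rational function, of degree $d$ say. Isogenous semistable abelian varieties have isogenous special fibres, so this function is totally ramified at the four points. The Riemann--Hurwitz formula gives $4(d-1)\leq2d-2$, so $d=1$. Hence any tuple of independent sections which change sign under $t\mapsto-t$ has property (*). This applies to sections in the group generated by the divisors $(\alpha_i,t)-\infty$.
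\end{example}

\subsection{The cusps}
Let $T$ be a local parameter at a cusp. Let $G$ be the Raynaud extension of $A$ over $K[\![T]\!]$ (see \cite[Chapters II and III]{FC}). It is either a torus, or an extension of an elliptic curve $E$ by a torus of rank one. It has the same $T$-adic completion as the semiabelian model of $A$. So $P$ defines a 1-motive $[\Z^n\to G]$ over $K[\![T]\!]$. At a cusp, $M$, $\cM$ and $H$ always refer to this 1-motive.

\begin{lemma}\label{lemma:cusp}
In a horizontal basis of $\cM$, the formal curve $\Fil$ is Zariski dense in the Grassmannian of subspaces of codimension two.
\end{lemma}
\begin{proof}
Over $\C$, the group $G$ is the completion of the analytic family obtained by dividing $\Lie A$ by the lattice of cycles invariant under local monodromy. Choose a symplectic basis adapted to this lattice. Then $\Fil$ is the kernel of the matrix obtained from $(1,\tau,z_1,\ldots,z_n)$ by deleting one or both columns of $\tau$. The entries after the identity block are algebraically independent, by Theorem \ref{thm:AS} at a nearby point.
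\end{proof}

The Pl\"ucker coordinates of $\Fil$ are therefore linearly independent elements of $K[\![T]\!]$. We fix $\nu$ such that, at every cusp, they are independent modulo $T^\nu$.

\section{The crystalline structure}\label{sec:crystal}
\subsection{The choice of prime}
Put $m:=(2n+13)\kappa$. After inverting finitely many primes of $K$, we may spread out $\overline S$ to a smooth proper curve on which the cusps are disjoint sections. Let $\cS$ be their complement. We may also spread out $A$ to a semiabelian scheme which is principally polarised and abelian over $\cS$, together with the $P_i$ and the 1-motives at the cusps. Cover $\cS$ by finitely many affine \emph{charts}, each having an \'etale coordinate and bases of the bundles above.

Choose an unramified prime of $K$ of degree one, of residue characteristic $p$, at which these models are defined and such that:
\begin{enumerate}
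\item $p>\max\{2m,\nu,d_0\}$;
\item on each chart $\Wr$ is nonzero modulo $p$, and at each cusp the Pl\"ucker coordinates are independent modulo $(p,T^\nu)$;
\item $A$ is ordinary at the generic point of $\cS_{\F_p}$, and the elliptic curves $E|_{T=0}$ at the cusps have ordinary reduction.
\end{enumerate}
The first two conditions exclude finitely many primes. After enlarging $K$, the third holds for a set of primes of density one. This follows from \cite[Corollary 2.9]{ogus1}, applied to one fibre of $A$ and to the squares of these elliptic curves.

We regard $K$ as a subfield of $\Q_p$, and $\Qb$ as a subfield of $\Qb_p$. We identify $\C_p$ with $\C$ as a field extension of $\Qb$. Let $k=\overline{\F}_p$, $W=W(k)$ and $K_0=W[1/p]$, and normalise $\val(p)=1$.

A residue disc of $\overline S$ is called \emph{good} if it contains no cusp, and \emph{cuspidal} otherwise. Each has a parameter $T$ defined over $W$, and carries a 1-motive $M=[\Z^n\to G]$ over $W[\![T]\!]$. On a good disc $G=A$, and we take $T$ to be a translate of the coordinate of a chart. On a cuspidal disc $T$ vanishes at the cusp. There, for $T(s)\neq0$, the fibre $G_s$ is the Raynaud extension of $A_s$. In particular $\Lie G_s=\Lie A_s$, endomorphisms of $A_s$ act on $G_s$, and relations among the $P_i(s)$ hold in $G_s$.

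\subsection{Logarithms and Frobenius}
The bundle with connection $\cM$ is given by the covariant Dieudonn\'e crystal of $M[p^\infty]$; see \cite{ABV} and \cite{AB}. It therefore defines a convergent $F$-isocrystal. We use two standard consequences (\cite{BO}, \cite{ogus2}).

First, $\cM$ is trivial on the residue disc of a point $\bar x$. Its space of horizontal sections is the rational Dieudonn\'e module of $M_{\bar x}$. The resulting description of the fibre at a point over a finite extension of $K_0$ is functorial for morphisms of 1-motives.

The points $P_i(\bar x)$ are torsion, so $M_{\bar x}$ splits canonically up to isogeny. This gives a canonical horizontal lift $\tilde a$ of each $a\in\Q^n$. Let $\ell_a$ be its image in $\Lie G$, an analytic section on the open disc. (Up to sign it is the $p$-adic logarithm of $P_a$.) By functoriality,
\begin{equation}\label{eq:log}
\ell_a(s)=\beta\,\ell_b(s)\qquad\text{for }s\in Z\text{ and }(a,b)\in\cR_s.
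\end{equation}
In a basis of $\Lie G$ given by two horizontal sections of $H$, the section $\ell_a$ is a vector $z_a=\sum a_iz_i$. By Theorem \ref{thm:AS} and Lemma \ref{lemma:cusp}, the $2n$ entries of the $z_i$ are algebraically independent on every disc.

Second, let $\Fr$ be the absolute Frobenius of $\cS_{\F_p}$. For an integer $e\geq0$ and a rational $\epsilon\in(0,1]$, consider the quasi-compact rigid space
\[
\cT(e,\epsilon):=\{(x,x')\in\cS(\sO_{\C_p})^2:x'\equiv\Fr^e\circ x\pmod{p^\epsilon}\}.
\]
On it there is a horizontal analytic isomorphism $\Phi:\cM_x\to\cM_{x'}$. On horizontal sections, $\Phi$ is induced by the relative Frobenius $M_{\bar x}\to M_{\bar x}^{(p^e)}=M_{\bar x'}$. It is a symplectic similitude on $H$, and it preserves the lifts $\tilde a$.

Suppose $s\in Z$ lies in a good disc, and $\sigma\in\Gal(\Qb_p|\Q_p)$ acts on $k$ by the $p^e$th power. Then the reduction of $\sigma\beta$ is the Frobenius twist of the reduction of $\beta$. Hence at the point $(s,\sigma s)$ we have
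\begin{equation}\label{eq:frob}
\Phi\circ\beta=(\sigma\beta)\circ\Phi.
\end{equation}

\subsection{Serre--Tate coordinates}\label{subsec:ST}
Let $W'$ be the Witt vectors of an algebraically closed field $k'$ of characteristic $p$. Let $M$ be a 1-motive over $W'[\![T]\!]$ with $\dim G=2$ and with ordinary special fibre. Then $M[p^\infty]$ is an extension of $(\Q_p/\Z_p)^r$ by $\mu_{p^\infty}^2$. Its class is a $2\times r$ matrix $q$ with entries in $1+(p,T)W'[\![T]\!]$. In other words, $M[p^\infty]$ is the $p$-divisible group of $[\Z^r\xrightarrow{q}\mathbb G_m^2]$.

It follows that $\cM$ has a basis $\alpha_1,\alpha_2,\gamma_1,\ldots,\gamma_r$ over $W'[\![T]\!]$ in which the $\alpha_i$ are horizontal, the $\gamma_j$ span $\Fil$, and $\nabla\gamma_j=\pm\sum_i d\log(q_{ij})\,\alpha_i$ (compare \cite{katz}). Take the horizontal basis which agrees with this one at $T=0$. In that basis $\Fil$ is the kernel of $(1,\tau)$, where
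\[
\tau_{ij}=\pm\log\bigl(q_{ij}(T)/q_{ij}(0)\bigr).
\]
The Pl\"ucker coordinates of a generator of $\det\Fil$ are the minors of $(1,\tau)$, multiplied by a unit of $W'[\![T]\!]$. If $M$ is a principally polarised abelian surface, the basis may be taken to be symplectic.

\section{Finiteness of points with many close conjugates}\label{sec:close}
In this section we prove the following result. It will be used for both ramified and unramified points.

\begin{proposition}\label{prop:close}
Fix integers $e_1=0,e_2,\ldots,e_m\geq0$ and a rational $\epsilon\in(0,1]$. Only finitely many $s\in Z$ lying in good discs have $m$ distinct conjugates $s=\sigma_1s,\ldots,\sigma_ms$ such that, for all $j$, the element $\sigma_j\in\Gal(\Qb_p|\Q_p)$ acts on $k$ by the $p^{e_j}$th power and $(s,\sigma_js)\in\cT(e_j,\epsilon)$.
\end{proposition}
\begin{proof}
Let $\cT$ be the quasi-compact space of tuples $(x_1,\ldots,x_m)$ with $(x_1,x_j)\in\cT(e_j,\epsilon)$ for all $j$. It carries isomorphisms $\Phi_j:\cM_{x_1}\to\cM_{x_j}$. Call a tuple \emph{coherent} if there are an invertible $\beta\in V_{x_1}$ and vectors $\xi,\eta\in\cM_{x_1}$, with $\eta\notin H$, such that for all $j$:
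\begin{enumerate}
\item $\beta_j:=\Phi_j\beta\Phi_j^{-1}$ satisfies $\varpi(\beta_j)=0$;
\item on $\Lie A_{x_j}$, the map $\beta_j$ sends the image of $\Phi_j\eta$ to the image of $\Phi_j\xi$.
\end{enumerate}
For $s\in Z$, the space $\cR_s$ contains a pair $(a,b)$ with $b\neq0$. By \eqref{eq:log} and \eqref{eq:frob}, the tuples in the statement are coherent, with $\xi=\tilde a$ and $\eta=\tilde b$.

Suppose there are infinitely many such $s$. We may choose infinitely many tuples, from distinct Galois orbits, which lie in a single affinoid of $\cT$ and have irreducible Zariski closure $\mathcal W$ in it. On $\mathcal W$ the $x_j$ are non-constant and pairwise distinct. The data $(\beta,\xi,\eta)$ are parametrised by a scheme of finite type over the Noetherian ring $\sO(\mathcal W)$. By Chevalley's theorem its image contains a dense open subset of $\Spec\sO(\mathcal W)$. Take a sufficiently general formal curve through a smooth point of this subset. We obtain pairwise distinct arcs $x_1,\ldots,x_m$ which form a coherent tuple over $\overline{\C(\!(u)\!)}$.

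By Lemma \ref{lemma:hecke}, some $c:=2n+13$ of these arcs are pairwise non-isogenous. In horizontal bases the $\Phi_j$ are constant. The coordinates of $\beta$, $\xi$ and $\eta$ generate a field $F$ of transcendence degree at most $5+2(n+4)=c$ over $\C$.

Fix one of the $c$ arcs. By \eqref{eq:humbert}, condition (1) is a nonzero polynomial equation over $F$ for its matrix $\tau$. Let $N$ be the matrix of $\beta_j$ on $\Lie A$. It has entries in $F(\tau)$. It is invertible of trace zero, and so is not scalar. Let $a$ and $b\neq0$ be the images of $\xi$ and $\eta$ in $F^n$. Condition (2) gives
\[
\sum_i(a_i-b_iN)z_i\in F(\tau)^2,
\]
and some $a_i-b_iN$ is nonzero. Hence $x_j$, $\tau$ and the $z_i$ together have transcendence degree at most $1+2+(2n-1)$ over $F$.

The total transcendence degree over $\C$, for the $c$ arcs, is therefore at most $c+c(2n+2)=c(3+2n)$. This contradicts Theorem \ref{thm:AS}.
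\end{proof}

\section{Bounding ramified points}\label{sec:ram}
Our aim in this section is the following proposition.

\begin{proposition}\label{prop:ram}
There is a $v_0>0$ such that $\val(T(s))\geq v_0$ for every $s\in Z$, where $T$ is the parameter on the residue disc of $s$.
\end{proposition}

Before proving it we record its consequence.

\begin{corollary}\label{cor:discs}
The set $Z$ is contained in finitely many closed discs, each lying in a residue disc.
\end{corollary}
\begin{proof}
We may assume that $v_0\leq1$ is rational. Let $s\in Z$ lie in a good disc, and let $\sigma$ be a lift of Frobenius. Modulo $p^{v_0}$ the point $s$ agrees with its reduction $\bar s$. So $(s,\sigma^es)\in\cT(e,v_0)$ for all $e\geq0$. If $\bar s$ has degree at least $m$ over $\F_p$, then $s,\sigma s,\ldots,\sigma^{m-1}s$ are distinct. By Proposition \ref{prop:close} this happens for finitely many $s$. Thus $Z$ meets finitely many residue discs, and Proposition \ref{prop:ram} applies on each.
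\end{proof}

\subsection{Taylor coefficients at the generic point}
On a chart $U$ over $\Z_p$, put $\varpi_i:=\nabla^i\varpi/i!$. For horizontal $\beta$, the values $\varpi_i(\beta)$ are the Taylor coefficients of $\varpi(\beta)$. The section $\varpi_i$ is integral for $i<p$.

\begin{lemma}\label{lemma:taylor}
There are an integer $i_0\geq1$ and a function $\delta\in\sO(U)$, nonzero modulo $p$, such that
\[
\delta\cdot V^\vee(U)\subset\sO(U)\,\varpi_0+\sum_{1\leq i\leq i_0}\sO(U)\,p\varpi_i.
\]
\end{lemma}
\begin{proof}
It is enough to show that, over the discrete valuation ring $\sO(U)_{(p)}$, the module spanned by $\varpi_0$ and all the $p\varpi_i$ contains $V^\vee$. We may check this after a faithfully flat extension to $W'=W(k')$, where $k'$ is an algebraic closure of the residue field. This extension is an ordinary $W'$-point of $U$, at which $\Wr$ is a unit. We use the coordinates of section \ref{subsec:ST} for $A$ on its formal neighbourhood.

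Suppose the containment fails. By duality there is a non-integral $\beta\in V\otimes W'[1/p]$ on which $\varpi_0$ and all the $p\varpi_i$ are integral. Multiply $\beta$ by a positive power of $p$ to make it primitive, and extend it horizontally. By \eqref{eq:humbert} we get a primitive vector $(c_0,\ldots,c_4)$, with $p\mid c_0$, such that
\[
g:=c_1\tau_{11}+c_2\tau_{12}+c_3\tau_{22}+c_4\det\tau\ \in\ W'[\![T]\!].
\]
We show that $c_1=\cdots=c_4=0$, which is a contradiction.

Let $\bar\tau$ be the image of $\tau$ over $k'[T]/(T^p)$. As $\Wr$ is a unit, the elements $1,\bar\tau_{11},\bar\tau_{12},\bar\tau_{22},\det\bar\tau$ are linearly independent over $k'$. For any unit $q$ of $W'[\![T]\!]$, the coefficients of $Tq'/q=\sum b_iT^i$ satisfy $b_{pi}\equiv b_i^p$ modulo $p$. Hence, for every $j\geq0$, the series $p^j\tau_{ab}$ is integral modulo $T^{p^{j+1}}$, and
\[
p^j\tau_{ab}\equiv\bar\tau_{ab}^{\,p^j}\pmod{(p,T^{p^{j+1}})}.
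\]

If $c_4\neq0$, then for large $j$ the series $p^{2j}g/c_4$ is congruent to $(\det\bar\tau)^{p^j}$, which is nonzero modulo $T^{p^{j+1}}$. This is impossible, since $g$ is integral. So $c_4=0$.

If $(c_1,c_2,c_3)\neq0$, let $c$ be an entry of least valuation. Then $p^jg/c$ is congruent to the $p^j$th power of a nontrivial $k'$-linear combination of the $\bar\tau_{ab}$. This is again nonzero modulo $T^{p^{j+1}}$, which is impossible for large $j$.
\end{proof}

\subsection{Good discs}
Fix $i_0$ and $\delta$ as in Lemma \ref{lemma:taylor}, with the same $i_0$ for all charts, and put $\epsilon:=1/(2i_0)$. Let $C$ bound the order of vanishing of $\delta$ and of $\Wr$ modulo $p$ at all $k$-points of all charts.

Let $s\in Z$ lie in a good disc. Put $t=T(s)$ and $v=\val(t)$, and suppose that
\begin{equation}\label{eq:small}
v<\epsilon,\qquad(C+4)v<\tfrac12.
\end{equation}
The reduction of $\beta$ defines a nonzero horizontal section $\beta(T)$ of $V$ on the disc, with coefficients in $K_0$. Let $f(T):=\varpi(\beta(T))\in K_0[\![T]\!]$. This series is nonzero, and it vanishes at all conjugates of $t$ over $K_0$. There are at least $1/v$ such conjugates, since $[K_0(t):K_0]\cdot v$ is a positive integer.

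\begin{lemma}\label{lemma:upper}
The series $f$ has at most $2/v$ zeroes in the disc $|T|\leq|t|$, counted with multiplicity.
\end{lemma}
\begin{proof}
Put $r=|t|=p^{-v}$, and write $|\cdot|_r$ for the Gauss norm. Let $\phi$ be the lift of Frobenius to $W[\![T]\!]$ with $\phi(T)=T^p$. Since $\beta(T)$ comes from an endomorphism of the special fibre, it is conjugate to $\phi^*\beta$ by the Frobenius of the crystal. Both this Frobenius and $p$ times its inverse are integral. Hence
\[
|f|_{r^{1/p}}\leq|\beta|_{r^{1/p}}\leq p\,|\beta|_r.
\]
On the other hand $|\Wr|_r\geq r^C$, and $|f^{(i)}|_r\leq r^{-i}|f|_r$. So Cramer's rule gives $|\beta|_r\leq r^{-C-4}|f|_r$. Together these give $|f|_{r^{1/p}}\leq p^{3/2}|f|_r$.

If $f$ has $N$ zeroes in $|T|\leq r$, then $|f|_{r^{1/p}}\geq p^{Nv(1-1/p)}|f|_r$. Thus $Nv(1-1/p)\leq3/2$, and the lemma follows since $p\geq5$.
\end{proof}

\begin{lemma}\label{lemma:lower}
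For every conjugate $t'$ of $t$ over $K_0$, the series $f$ has at least $p$ zeroes in the disc $|T-t'|\leq p^{-\epsilon}$, counted with multiplicity.
\end{lemma}
\begin{proof}
Write $f(t'+X)=\sum f_iX^i$, so that $f_i=\varpi_i(\beta(t'))$ and $f_0=0$. For $i<p$ we have $|f_i|\leq|\beta(t')|$. By \eqref{eq:small}, $|\delta(t')|\geq p^{-Cv}>p^{-1/2}$. Lemma \ref{lemma:taylor} then gives an $i\leq i_0$ with $|f_i|>p^{1/2}|\beta(t')|$. For this $i$ we have $|f_i|p^{-i\epsilon}>|\beta(t')|$. So on $|X|\leq p^{-\epsilon}$ the dominant terms of the series have degree at least $p$.
\end{proof}

The discs in Lemma \ref{lemma:lower} lie inside $|T|\leq|t|$, and any two are equal or disjoint. By Lemma \ref{lemma:upper} there are at most $2/(pv)$ of them. So one of them contains at least $p/2>m$ conjugates of $t$. These correspond to conjugates of $s$ under inertia.

We now apply Proposition \ref{prop:close} with all $e_j=0$. It shows that only finitely many $s\in Z$ in good discs satisfy \eqref{eq:small}. This proves Proposition \ref{prop:ram} for good discs.

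\subsection{Cuspidal discs}
On a cuspidal disc the 1-motive $M$ has ordinary special fibre. Let $q$ be its matrix of Serre--Tate coordinates. For $c\in\Z_p^2\otimes\Z_p^r$ put $q^c:=\prod q_{ij}^{c_{ij}}$.

Suppose that $c$ is primitive. Independence of the Pl\"ucker coordinates modulo $(p,T^\nu)$ is preserved by a change of basis over $W$. So $\sum c_{ij}\tau_{ij}$ is nonzero modulo $(p,T^\nu)$. Therefore $q^c-1$ has a unit coefficient in some degree less than $\nu$. By Weierstrass preparation, its zeroes in the open disc have valuation at least $1/\nu$. So the following lemma completes the proof of Proposition \ref{prop:ram}.

\begin{lemma}
If $s\in Z$ lies in a cuspidal disc, then $q^c(s)=1$ for some primitive $c$.
\end{lemma}
\begin{proof}
There is a quotient of $A_s^n$, of dimension at least two, in which $P(s)$ vanishes. Passing to Raynaud extensions over a finite extension $K_1$ of $K_0$, we get a surjection $G_s^n\to G'$ killing $P(s)$, with $\dim G'\geq2$. It extends to a morphism from the 1-motive $[\Z\to G_s^n]\subset M_s^n$ to $[0\to G']$.

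The rational Tate modules of these objects are extensions of an \'etale part by a multiplicative part, and $G_s^n\to G'$ is surjective on both parts. So the \'etale part for $[\Z\to G_s^n]$ contains a vector $(y_1,\ldots,y_n)\in(\Q_p^r)^n$ which lifts $1\in\Z$ and maps to zero in the \'etale part for $G'$. Here $y_i$ lifts the $i$th basis vector of $\Z^n$, so the $y_i$ are independent.

Let $(\chi_1,\ldots,\chi_n)$ be the pullback of a character of the multiplicative part for $G'$, and put $c=\sum\chi_i\otimes y_i$. By functoriality of extension classes, the Kummer class of $q^c(s)$ vanishes in $H^1(K_1,\Q_p(1))$. Independent characters give independent vectors $c$. Hence the saturated module
\[
\{c\in\Z_p^2\otimes\Z_p^r:q^c(s)\text{ is a root of unity}\}
\]
has rank at least two. The map $c\mapsto q^c(s)$ sends it to the finite cyclic group $\mu_{p^\infty}(K_1)$. So the kernel of this map contains a primitive vector.
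\end{proof}

\section{Bounding the degree}\label{sec:deg}
In this section we prove Theorem \ref{thm:deg}. The $[K(s):K]$ conjugates of a point $s\in Z$ all lie in $Z$. By Corollary \ref{cor:discs}, it suffices to bound the number of them in a fixed closed disc. The uniformity comes from the following result.

\begin{theorem}[Lipshitz, \cite{lipshitz}]\label{thm:lip}
For a morphism of affinoid varieties over $\C_p$, the number of isolated points of a fibre is bounded.
\end{theorem}

In particular, let $f_1$ and $f_2$ range over a finite-dimensional space of analytic functions on a closed polydisc. Then the number of isolated points of $\{f_1=f_2=0\}$ is bounded. To see this, scale the coefficients of $f_1$ and $f_2$ into the unit polydisc, and project the universal zero locus to it. All the functions below lie in finite-dimensional spaces which do not depend on $s$.

\subsection{Equations in one variable}
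\begin{lemma}\label{lemma:cases}
For $s\in Z$, one of the following holds.
\begin{enumerate}
\item $P_b(s)$ is torsion for some $b\neq0$.
\item There are $(a,b),(a',b')\in\cR_s$ with $a\wedge b'+b\wedge a'\neq0$.
\item $\dim\cR_s=2$, and $\cR_s$ contains a pair $(a,b)$ of linearly independent vectors.
\end{enumerate}
\end{lemma}
\begin{proof}
Over $\Q(\sqrt D)$, the space $\cR_s$ is the sum of the two eigenspaces of $(a,b)\mapsto(Db,a)$. These have the form $\{(\pm\sqrt D\,b,b):b\in U^\pm\}$. On them, the bilinear expression in (2) equals $\pm2\sqrt D\,b\wedge b'$.

So if (2) fails, $U^+$ and $U^-$ have dimension at most one. As $\dim\cR_s\geq2$, both are lines. If they coincide, this line is rational and (1) holds. Otherwise any element of $\cR_s$ outside the two eigenspaces satisfies (3).
\end{proof}

In case (1), all conjugates of $s$ are zeroes of $\ell_b$. In case (2), since $\beta$ has trace zero on the Lie algebra, \eqref{eq:log} shows that they are zeroes of
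\[
\det(\ell_a,\ell_{b'})+\det(\ell_b,\ell_{a'}).
\]
By the algebraic independence of the entries of the $z_i$, neither function vanishes identically on any disc. So the degree is bounded in cases (1) and (2). Case (3) does not occur on $Z_H^{[3]}$, so this proves the first assertion of Theorem \ref{thm:deg}.

From now on we are in case (3), and we fix $(a,b)$ as in the lemma. On a cuspidal disc there is again an equation in one variable.

Suppose first that $G$ has toric rank one. Then $\beta$ acts on the torus by a rational number $c$ with $c^2=D$, and so on $\Lie E$ by $-c$. Every conjugate in the disc is therefore a zero of the image of $\ell_{a+cb}$ in $\Lie E$, for one of the two choices of $c$.

Suppose next that $G$ is a torus. At any point of the disc, the monodromy pairing is a multiple of a fixed positive definite form on the character lattice. Rosati-symmetric endomorphisms are self-adjoint for it. Let $Q$ be the dual quadratic form on $\Lie G$. Every conjugate in the disc is a zero of $Q(\ell_a)-DQ(\ell_b)$.

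As $a$ and $b$ are independent, none of these functions vanishes identically. So the number of conjugates in cuspidal discs is bounded.

\subsection{The Frobenius pairing}
Let $\mathcal D$ and $\mathcal D'$ be closed discs inside the good residue discs of $\bar x$ and $\Fr(\bar x)$. Then $\mathcal D\times\mathcal D'\subset\cT(1,\epsilon)$ for some $\epsilon$.

Trivialise $\det\Lie A$ on both discs. For $y\in\Lie A$, define $y^\flat\in L$ by requiring $\langle w,y^\flat\rangle=\det(w,y)$ for all $w\in\Lie A$. On $\mathcal D\times\mathcal D'$ define the analytic pairing
\[
h:\Lie A_x\times\Lie A_{x'}\to\C_p,\qquad h(y,y'):=\langle\Phi y^\flat,y'^\flat\rangle.
\]
It is zero at a point exactly when $\Phi L_x=L_{x'}$. We use primes for values at $x'$. Let $\mathcal X(a,b,D)\subset\mathcal D\times\mathcal D'$ be the analytic set defined by
\begin{equation}\label{eq:pair}
h(\ell_a,\ell_b')=h(\ell_b,\ell_a'),\qquad h(\ell_a,\ell_a')=D\cdot h(\ell_b,\ell_b').
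\end{equation}
Fix a lift of Frobenius $\sigma\in\Gal(\Qb_p|\Q_p)$.

\begin{lemma}\label{lemma:pair}
If $s_1$ is a conjugate of $s$ over $K$ with $(s_1,\sigma s_1)\in\mathcal D\times\mathcal D'$, then $(s_1,\sigma s_1)\in\mathcal X(a,b,D)$.
\end{lemma}
\begin{proof}
Write $\beta$ for the corresponding endomorphism at $s_1$, and put $\beta'=\sigma\beta$. Since $\beta$ is self-adjoint and has trace zero on $\Lie A$, we have $(\beta y)^\flat=-\beta y^\flat$. The same holds for $\beta'$. Together with \eqref{eq:frob}, this gives
\[
h(\beta y,y')=h(y,\beta'y').
\]
Both equations now follow from $\ell_a=\beta\ell_b$, $\ell_a'=\beta'\ell_b'$ and $\beta'^2=D$.
\end{proof}

\begin{proposition}\label{prop:isolated}
Suppose that $P$ has property (*). Let $(s_1,s_1')$ be a $\Qb$-point of $\mathcal X(a,b,D)$ with $\ell_b(s_1)\neq0$ and $\ell_b(s_1')\neq0$. Then it is an isolated point of $\mathcal X(a,b,D)$.
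\end{proposition}
\begin{proof}
Otherwise there is a non-constant formal curve $(x,x')$ through the point on which \eqref{eq:pair} holds. Use $\Phi$ to identify $\cM_x$ with $\cM_{x'}$. Choose a horizontal symplectic basis of $H$ whose first two vectors span a plane transverse to both $L_x$ and $L_{x'}$. We obtain period coordinates $(\tau,z)$ and $(\tau',z')$. In these coordinates, $h$ is a nonzero multiple of the bilinear form with matrix $J:=\adj(\tau-\tau')$. So
\begin{equation}\label{eq:coord}
z_a^{\,t}Jz_b'=z_b^{\,t}Jz_a',\qquad z_a^{\,t}Jz_a'=D\,z_b^{\,t}Jz_b'.
\end{equation}

\emph{Suppose one of $x,x'$ is constant}, say $x'$. The entries of $\tau$, $z_a$ and $z_b$ are algebraically independent. So $J$ is invertible, and the first equation forces $z_b'=0$. This contradicts $\ell_b(s_1')\neq0$. The case where $x$ is constant is the same.

\emph{Suppose $x$ and $x'$ are non-isogenous arcs.} By Theorem \ref{thm:AS}, the $14$ entries of $\tau,\tau',z_a,z_b,z_a',z_b'$ have transcendence degree at least $15-2=13$. However, \eqref{eq:coord} defines a subset of codimension at least two in $\mathbb A^{14}$. Indeed, the locus $J=0$ has codimension three. For fixed $J\neq0$, the two equations are non-proportional bilinear forms of rank at least two, and such forms are irreducible polynomials. This is a contradiction.

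\emph{Suppose $x$ and $x'$ are isogenous arcs.} Let $\rho:A_x\to A_{x'}$ be an isogeny of degree dividing $d_0$, as in Lemma \ref{lemma:hecke}. It extends over $\C[\![u]\!]$ and acts horizontally. So $g:=\Phi^{-1}\rho$ is a constant automorphism of $H$, which carries $L_x$ to $\Phi^{-1}L_{x'}$.

We first show that $J\neq0$. If $J=0$, then $g$ preserves $L_x$. As $L_x$ is Zariski dense in the Lagrangian Grassmannian, $g$ is a scalar. Specialise to $u=0$ and reduce modulo $p$. This shows that $g$ is the crystalline realisation of an element of $\End^0(A_{\bar x})$ of degree $\deg(\rho)/p^2$. Its trace is rational, so $g\in\Q$ and $g^4=\deg(\rho)/p^2$. This is impossible, because $p\nmid\deg\rho$.

Now consider the points
\[
R_1=P_a(x),\quad R_2=P_b(x),\quad R_1'=\rho^{-1}P_a(x'),\quad R_2'=\rho^{-1}P_b(x')
\]
of $A_x$. They are algebraic over $\C(x)$. Both $R_1,R_2$ and $R_1',R_2'$ are independent pairs. Let $\Lambda'$ be the $\Q$-span of all four. Choose vectors $z_R$ for $R$ in a basis of $\Lambda'$, and extend linearly. By Theorem \ref{thm:AS}, the entries of the chosen vectors are algebraically independent over $\C(\tau)$.

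The matrix $\tau'$ has entries in $\C(\tau)$. There is an $N\in\GL_2(\C(\tau))$, namely the matrix of $\rho$ on Lie algebras, such that $z_a'\equiv Nz_{R_1'}$ and $z_b'\equiv Nz_{R_2'}$ modulo $\C(\tau)^2$. So \eqref{eq:coord} consists of polynomial identities over $\C(\tau)$. Put $B:=JN\neq0$. The parts of degree two give
\[
z_{R_1}^{\,t}Bz_{R_2'}=z_{R_2}^{\,t}Bz_{R_1'},\qquad z_{R_1}^{\,t}Bz_{R_1'}=D\,z_{R_2}^{\,t}Bz_{R_2'}.
\]
For a two-dimensional space $U$ we have
\[
\Sym^2(\Lambda'\otimes U)=(\Sym^2\Lambda'\otimes\Sym^2U)\oplus(\wedge^2\Lambda'\otimes\wedge^2U).
\]
Hence the identities hold separately for the symmetric and alternating parts of $B$.

If the symmetric part is nonzero, then $R_1R_2'=R_2R_1'$ and $R_1R_1'=DR_2R_2'$ in $\Sym^2\Lambda'$. By unique factorisation, the first equation gives $R_i'=cR_i$ for some $c\neq0$. The second then gives $R_1^2=DR_2^2$, which contradicts independence.

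So $B$ is alternating, and $R_1\wedge R_2'=R_2\wedge R_1'$. This forces $R_1'$ and $R_2'$ to lie in the span of $R_1$ and $R_2$. Write $R_i'=\sum_j\iota_{ji}R_j$. The equation then reads $\iota_{22}=-\iota_{11}$. Thus $\rho$, the plane $\Pi=\Q P_a+\Q P_b$ and $\iota$ define a symmetry of $P$, on a finite cover of the Zariski closure of $(x,x')$. This contradicts property (*).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:deg}]
Assume property (*). It remains to count the conjugates $s_1$ of $s$ in good discs, in case (3) of Lemma \ref{lemma:cases}. By Corollary \ref{cor:discs}, the pairs $(s_1,\sigma s_1)$ lie in a fixed finite collection of polydiscs $\mathcal D\times\mathcal D'$.

The section $\ell_b$ has a bounded number of zeroes on each closed disc. So it vanishes at $s_1$ or at $\sigma s_1$ for a bounded number of $s_1$. For the other conjugates, $(s_1,\sigma s_1)$ is an isolated point of $\mathcal X(a,b,D)$, by Lemma \ref{lemma:pair} and Proposition \ref{prop:isolated}. By Theorem \ref{thm:lip}, the number of such points is bounded independently of $(a,b,D)$.
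\end{proof}

\end{document}
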